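\documentclass[oneside,10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbf{E}}
\newcommand{\tE}{\widetilde{\mathbf{E}}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Sharp inequalities on bounded symmetric domains]{Sharp inequalities for Bergman spaces on bounded symmetric domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega$ be an irreducible bounded symmetric domain, classical or exceptional. We prove that the inclusion of weighted Bergman spaces $A^p_\nu(\Omega)\subset A^q_\kappa(\Omega)$, $q/\kappa=p/\nu$, has norm one for every $p>0$ and every admissible weight $\nu$, provided that $\kappa-\nu$ lies in the Wallach set. This is always the case when $q\ge 3p/2$. The extremal functions are the powers of the reproducing kernels. As a consequence, the Burbea inequality holds on $\Omega$ for all exponents and all weights. The proof rests on a sharp entropy inequality for a convolution operator on $\Omega$.
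\end{abstract}

\maketitle

\section{Introduction and statement of the main theorem}

\subsection{Introduction}
The subject of this paper is a family of inequalities which descends from Carleman's analytic form of the isoperimetric inequality~\cite{CARLEMAN}. We first describe the spaces involved and the case in which they are Hilbert spaces.

Let $\Omega\subset V=\mathbf{C}^d$ be an irreducible bounded symmetric domain in its circled realization. Denote by $r$ its rank, by $a,b$ its multiplicities, by $g=2+a(r-1)+b$ its genus, and by $h(z,\zeta)$ its generic norm. We write $h(z)=h(z,z)$. The basic example is the set of $r\times n$ matrices ($r\le n$) of operator norm less than one. There $h(z,\zeta)=\det(1-z\zeta^*)$, $a=2$ and $b=n-r$. For $r=1$ it is the unit ball.

The measure $dm=h(z)^{-g}dz$ is invariant under the automorphisms of $\Omega$. For $\nu>g-1$, and only then, there is a constant $c_\nu$ for which
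\begin{equation*}
d\mu_\nu=\omega_\nu\,dm,\qquad \omega_\nu=c_\nu h^\nu,
\end{equation*}
is a probability measure. The weighted Bergman space $A^p_\nu$ consists of the analytic functions in $L^p(\mu_\nu)$, and we denote its (quasi)norm by $\|\cdot\|_{p,\nu}$. The reproducing kernel of $A^2_\nu$ is $h(z,\zeta)^{-\nu}$. Aronszajn's theorem on products of kernels therefore gives the following.

\begin{theorem}[cf.~\cite{ARONSZAJN,BURBEA}]\label{TH.HILBERT}
Let $f_j\in A^2_{\nu_j}$ for $j=1,\dots,l$, and let $\kappa=\sum_j\nu_j$. Then
\begin{equation*}
\Big\|\prod_{j=1}^l f_j\Big\|_{2,\kappa}\le\prod_{j=1}^l\|f_j\|_{2,\nu_j}.
\end{equation*}
\end{theorem}

In particular,
\begin{equation}\label{INEQ.QUESTION}
\|f\|_{sp,s\nu}\le\|f\|_{p,\nu}
\end{equation}
holds if $p=2$ and $s$ is an integer. One would like to remove both restrictions.

In the disc the restriction on $p$ is removed for Hardy spaces by the Riesz factorization. Markovi\'c~\cite{MARKOVIC} removed it in the polydisc by an induction on the dimension based on logarithmically subharmonic functions. Neither tool is available in an irreducible domain of dimension $d>1$.

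The restriction on $s$ lies deeper. For the disc, \eqref{INEQ.QUESTION} with real $s$ was asked for in~\cite{BBHOP} and, in the language of Wehrl entropies, in~\cite{LIEB.SOLOVEJ}. Kulikov~\cite{KULIKOV} proved it by means of the isoperimetric inequality in the hyperbolic plane; see also~\cite{FRANK}. The case of the ball follows from Kalaj's recent solution of the isoperimetric problem in complex hyperbolic space~\cite{KALAJ}. That method needs the invariant gradient of $h$ to have constant length on each level set of $h$, which is false when $r\ge2$. For $r\ge 2$ the results we have found in the literature concern $p=2$ and integer $s$; see~\cite{HAASTRECHT.ZHANG}.

Our aim is to prove~\eqref{INEQ.QUESTION} in every rank, for all $p$, all $\nu$, and a set of real $s$ which always contains $[3/2,\infty)$.

\subsection{Bounded symmetric domains and Jordan triples}
The facts listed here may be found in~\cite{LOOS,FK.PAPER,FK.BOOK}. Let $G$ be the identity component of the automorphism group of $\Omega$, and let $K$ be the stabilizer of $0$. The group $G$ is unimodular, and we normalize its Haar measure so that $\psi\mapsto\psi(0)$ carries it to $m$. The group $K$ acts irreducibly on $V$ by unitary maps, and it contains the maps $z\mapsto e^{it}z$. Put
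\begin{equation*}
n_0=1+\tfrac a2(r-1),\qquad \nu_0=d/r=n_0+b,\qquad\text{so that}\quad g=n_0+\nu_0 .
\end{equation*}

The space $V$ carries a Jordan triple product $\{x,y,z\}$, which for matrices is $xy^*z+zy^*x$. One writes
\begin{gather*}
D(x,y)z=Q(x,z)y=\{x,y,z\},\qquad Q(x)=\tfrac12Q(x,x),\\
B(x,y)=I-D(x,y)+Q(x)Q(y).
\end{gather*}
The inner product is given by $\tr D(x,y)=g\langle x,y\rangle$. Minimal tripotents have norm one, $D(x,y)^*=D(y,x)$, and $\langle Q(x)\xi,\eta\rangle=\langle Q(x)\eta,\xi\rangle$. We will use the identities
\begin{equation}\label{EQ.JORDAN}
\begin{gathered}
Q(Q(x)y)=Q(x)Q(y)Q(x),\\
Q(z)Q(x,y)=D(z,x)D(z,y)-D(Q(z)x,y).
\end{gathered}
\end{equation}

A frame is an ordered system $e_1,\dots,e_r$ of orthogonal minimal tripotents. The group $K$ acts transitively on frames. Every $w\in\Omega$ has the form $w=\sum w_ie_i$ with $0\le w_i<1$, and then $h(w)=\prod y_i$, where $y_i=1-w_i^2$. In the variables $\tau_i=w_i^2$, Lebesgue measure has density proportional to $\prod\tau_i^b\prod_{i<j}|\tau_i-\tau_j|^a$.

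A frame gives the orthogonal Peirce decomposition of $V$ into spaces $V_{ij}=V_{ji}$, $0\le i\le j\le r$. Here $V_{00}=0$, and $V_{0j}$, $V_{jj}$, $V_{ij}$ $(0<i<j)$ have dimensions $b$, $1$, $a$. On $V_{ij}$ we have $D(e_l,e_l)=\delta_{il}+\delta_{jl}$ and $B(w,w)=y_iy_j$, with $y_0=1$. The domain is of tube type if $b=0$.

We write $\partial_\xi f=\partial f(\xi)$ and $\bar\partial_\xi f=\bar\partial f(\xi)$. If $\zeta^z$ denotes the quasi-inverse, which for matrices is $\zeta(1-z^*\zeta)^{-1}$, then
\begin{equation}\label{EQ.LOGH}
\partial_\xi\log h(z,\zeta)=-\langle\xi,\zeta^z\rangle .
\end{equation}
The transvection $\psi_z(w)=z+B(z,z)^{1/2}w^{-z}$ belongs to $G$ and has inverse $\psi_{-z}$. It satisfies $\psi_z(w)=w+z-Q(w)z+O(|z|^2)$ and
\begin{equation}\label{EQ.MOBIUS}
h_\zeta(z):=h(\psi_\zeta^{-1}(z))=\frac{h(z)\,h(\zeta)}{|h(z,\zeta)|^2}.
\end{equation}

Lengths of $(1,0)$-forms are taken in the $G$-invariant metric which is Euclidean at $0$. We let $\Delta$ be the invariant Laplacian which equals $\sum\partial_j\bar\partial_j$ at $0$. For $\Phi=-\log h$ one has
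\begin{equation}\label{EQ.PHI}
\Delta\Phi=d,\qquad |\partial\Phi|^2=|z|^2\le r,\qquad 0\le\Delta|z|^2=\tr B(z,z)\le d .
\end{equation}

\subsection{The main result}
For $\eps>0$ the kernel $h(z,\zeta)^{-\eps}$ is positive definite exactly when $\eps$ belongs to the Wallach set
\begin{equation*}
W=\Big\{\tfrac a2,\,2\tfrac a2,\dots,(r-1)\tfrac a2\Big\}\cup\Big((r-1)\tfrac a2,\,\infty\Big).
\end{equation*}
A function $U\ge0$ is logarithmically plurisubharmonic if $\log U$ is plurisubharmonic.

\begin{theorem}\label{TH.MAIN}
Let $\nu>g-1$ and $\kappa-\nu\in W$. If $U\in L^1(\mu_\nu)$ is logarithmically plurisubharmonic in $\Omega$, then
\begin{equation}\label{INEQ.MAIN}
\int_\Omega U^{\kappa/\nu}d\mu_\kappa\le\Big(\int_\Omega U\,d\mu_\nu\Big)^{\kappa/\nu}.
\end{equation}
Equality holds if and only if $U(z)=C|h(z,\zeta)|^{-2\nu}$ for some $\zeta\in\Omega$ and $C\ge0$.

In particular, if $0<p<\infty$ and $q=p\kappa/\nu$, then
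\begin{equation*}
\|f\|_{q,\kappa}\le\|f\|_{p,\nu},\qquad f\in A^p_\nu,
\end{equation*}
with equality exactly for the functions $f(z)=c\,h(z,\zeta)^{-2\nu/p}$.
\end{theorem}

\begin{remark}
Since $\nu>g-1>(r-1)a$, the theorem gives~\eqref{INEQ.QUESTION} for every $s\ge3/2$ on every domain. If $a\le2$ it also covers every pair of integer weights $\nu<\kappa$. If $r=1$ it covers every $s>1$, so the contractive inclusions of~\cite{KULIKOV,KALAJ} are recovered without an isoperimetric inequality. The values of $s$ which we do not reach are described at the end of the paper.
\end{remark}

\begin{remark}
The outline of the proof is as follows. We construct an invariant Markov operator $T$ with $T\omega_\kappa=\omega_\nu$. Then~\eqref{INEQ.MAIN} follows from a sharp entropy inequality for $T$ in which analyticity plays no role (Theorem~\ref{TH.ENTROPY}). For Gaussian measures the corresponding statements are the theorems of Janson~\cite{JANSON} and Nelson~\cite{NELSON}.

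To prove the entropy inequality we perturb an almost extremal density in two ways. One is the heat flow, as in Stam's proof of the entropy power inequality~\cite{STAM}. The other is multiplication by affine functions after centering, an idea taken from Frank and Lieb~\cite{FRANK.LIEB} and from Eldan's stochastic localization~\cite{ELDAN}. The two perturbations give opposite bounds for the same quantity. They are tied together by a contraction property of the Fisher information (Theorem~\ref{TH.FISHER}), whose proof takes most of the work.
\end{remark}

\section{Preliminaries for the proof}

In this section and the next, $\nu>g-1$ and $\eps=\kappa-\nu\in W$.

\subsection{An averaging operator}
Fix a maximal tripotent $e$ and let $J=\{x\in V:Q(e)x=x\}$. This is a simple Euclidean Jordan algebra with unit $e$, rank $r$ and dimension $rn_0$. We write $P$, $\det$ and $\tr$ for its quadratic representation, determinant and trace, and $\le$ for the order defined by its cone.

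The polynomials on $J$ are the direct sum of spaces $\mathcal P_\m$, indexed by partitions $\m=(m_1,\dots,m_r)$ and invariant under every $P(x)$. Let $\varphi_\m\in\mathcal P_\m$ be the spherical polynomial with $\varphi_\m(e)=1$, and put $(\alpha)_\m=\prod_j(\alpha-\frac a2(j-1))_{m_j}$. We need the Faraut--Kor\'anyi expansion~\cite{FK.PAPER}
\begin{equation}\label{EQ.FK}
h(z,\zeta)^{-\alpha}=\sum_\m(\alpha)_\m K_\m(z,\zeta).
\end{equation}
Its terms belong to inequivalent $K$-types, and for $x\in J$ they satisfy
\begin{equation}\label{EQ.FK.2}
\begin{gathered}
K_\m(x,x)=K_\m(e,e)\varphi_\m(x^2),\\
\int_K|K_\m(kx,\zeta)|^2dk=\frac{\varphi_\m(x^2)}{(\nu_0)_\m}K_\m(\zeta,\zeta).
\end{gathered}
\end{equation}

For $\alpha\in W$ the Riesz distribution $R_\alpha$ is a positive measure on the closed cone. If $\alpha>n_0-1$, it has density proportional to $\det(x)^{\alpha-n_0}$. For $f\in\mathcal P_\m$ the Laplace transform of $fR_\alpha$ is $(\alpha)_\m\det(y)^{-\alpha}f(y^{-1})$; see~\cite[Chapters VII and XI]{FK.BOOK}.

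Given also $\alpha'>n_0-1$, let $\mathrm B_{\alpha,\alpha'}$ be the probability measure on $\{0\le x<e\}$ proportional to $\det(e-x)^{\alpha'-n_0}dR_\alpha(x)$. Then
\begin{equation}\label{EQ.BETA}
\int f\,d\mathrm B_{\alpha,\alpha'}=\frac{(\alpha)_\m}{(\alpha+\alpha')_\m}f(e),\qquad f\in\mathcal P_\m .
\end{equation}
Indeed, Laplace transforms show that $(fR_\alpha)*R_{\alpha'}=\frac{(\alpha)_\m}{(\alpha+\alpha')_\m}fR_{\alpha+\alpha'}$. Compare the densities at a generic point $x$ and move $x$ to $e$ by $P(x^{-1/2})$. These beta measures are used in a similar way for Bessel functions in~\cite{ROSLER.VOIT}.

Let $\beta$, $\beta'$ and $k$ be independent random variables, distributed according to $\mathrm B_{\eps,\nu}$, $\mathrm B_{\nu_0,\kappa-\nu_0}$ and the Haar measure of $K$. Put $\tau=P(\beta^{1/2})\beta'$, so that $0\le\tau\le\beta<e$. By~\eqref{EQ.BETA},
\begin{equation}\label{EQ.COND}
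\E[f(\tau)\mid\beta]=\frac{(\nu_0)_\m}{(\kappa)_\m}f(\beta),\qquad f\in\mathcal P_\m .
\end{equation}
Choose measurably a spectral decomposition $\tau=\sum w_i^2c_i$ with $w_i\ge0$, and set
\begin{equation}\label{EQ.RANDOM}
e_i=kc_i,\quad w=\sum w_ie_i,\quad y_i=1-w_i^2,\quad
\sigma_i=\frac{\kappa-\nu_0}\nu\langle e-\beta,c_i\rangle .
\end{equation}
Finally, define
\begin{equation*}
\tE[\,\cdot\,]=\frac{c_\nu}{c_\kappa}\E[h(w)^{-\kappa}\,\cdot\,],\qquad
Tf(\psi(0))=\tE f(\psi(w))\quad(\psi\in G).
\end{equation*}
The law of $w$ is $K$-invariant, so $T$ is well defined and commutes with $G$. The substitution $\psi\mapsto\psi\psi_w^{-1}$ in the Haar integral shows that $T$ is symmetric with respect to $m$.

\begin{lemma}\label{LE.T}
We have $\tE1=1$ and $T\omega_\kappa=\omega_\nu$. If $f$ is plurisubharmonic and bounded above, then $Tf\ge f$. The function $T\Phi-\Phi$ is a finite constant. Moreover,
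\begin{equation}\label{INEQ.SIGMA}
\tE\sum_{i=1}^r\frac{\sigma_i^2}{y_i}\le r\,\frac{(\kappa-\nu_0)(\nu-\nu_0)}{\nu^2}.
\end{equation}
\end{lemma}

\begin{proof}
By~\eqref{EQ.BETA} and~\eqref{EQ.COND}, $\E\varphi_\m(\tau)=(\nu_0)_\m(\eps)_\m/(\kappa)_\m^2$. So~\eqref{EQ.FK} and~\eqref{EQ.FK.2} give
\begin{equation*}
\E|h(w,\zeta)|^{-2\kappa}=\sum_\m(\eps)_\m K_\m(\zeta,\zeta)=h(\zeta)^{-\eps}.
\end{equation*}
In view of~\eqref{EQ.MOBIUS}, this says that $T\omega_\kappa=\omega_\nu$. Integrating against $m$ we find $\tE1=1$.

The law of $w$ is invariant under $w\mapsto e^{it}w$. This gives $Tf\ge f$, and by~\eqref{EQ.MOBIUS} it also gives $T\Phi=\Phi+\tE\Phi(w)$. The constant equals $\int\Phi\,d\mu_\nu-\int\Phi\,d\mu_\kappa$, which is finite.

By~\eqref{EQ.FK}, \eqref{EQ.FK.2} and~\eqref{EQ.COND}, $\E[h(w)^{-\kappa}\mid\beta]=\det(e-\beta)^{-\nu_0}$. Hence $\beta$ has the law $\mathrm B_{\eps,\nu-\nu_0}$ under $\tE$, and
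\begin{equation*}
\tE\tr(e-\beta)=r\,\frac{\nu-\nu_0}{\kappa-\nu_0}.
\end{equation*}
Since $\tau\le\beta<e$, we have $0\le\langle e-\beta,c_i\rangle\le y_i$, and~\eqref{INEQ.SIGMA} follows.
\end{proof}

\subsection{A polarization of the Bergman operator}
We distinguish two cases. If $V$ is the triple of $r\times n$ matrices (the \emph{matrix case}), put
\begin{equation*}
\gamma=\nu_0=n,\qquad Y(z;x,\zeta)\xi=(1-zx^*)\,\xi\,(1-\zeta^*z),\qquad N(z;x,\zeta)=xz^*\zeta .
\end{equation*}
For every other $V$ (the \emph{Jordan case}), put
\begin{gather*}
\gamma=g/2,\qquad N(z;x,\zeta)=\tfrac12\{x,z,\zeta\},\\
Y(z;x,\zeta)=I-\tfrac12D(z,x+\zeta)+\tfrac12Q(z)Q(x,\zeta).
\end{gather*}
By the classification, $\gamma=\nu_0$ with two exceptions: the skew-symmetric matrices of order $2r+1\ge5$, and the exceptional triple of dimension $16$.

\begin{lemma}\label{LE.Y}
For $z,x,\zeta\in\Omega$ and $\xi\in V$, we have $Y^*\zeta^z=\zeta-N$ and $Y^*x^z=x-N$. The divergence of the analytic vector field $z\mapsto Y\xi$ equals
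\begin{equation*}
-\langle\xi,(g-\gamma)x+\gamma\zeta-gN\rangle .
\end{equation*}
\end{lemma}

\begin{proof}
In the matrix case $Y^*\eta=(1-xz^*)\eta(1-z^*\zeta)$, which gives the first two formulas. The divergence is $-r\tr(x^*\xi)-n\tr(\xi\zeta^*)+(r+n)\tr(x^*\xi\zeta^*z)$, as claimed.

In the Jordan case, consider $V$ as a Jordan algebra with product $\frac12\{\cdot,z,\cdot\}$ and adjoin a unit. The quadratic representation of $x$ is $Q(x)Q(z)$, so $Y^*$ is the polarized quadratic representation of the pair $1-x$, $1-\zeta$. It sends $(1-\zeta)^{-1}=1+\zeta^z$ to $1-x$, and it sends $1$ to $1-x-\zeta+N$. Thus $Y^*\zeta^z=\zeta-N$, and the second formula follows by symmetry. The divergence is
\begin{equation*}
-\tfrac12\tr D(\xi,x+\zeta)+\tfrac12\tr D(z,\{x,\xi,\zeta\})=-\tfrac g2\langle\xi,x+\zeta-2N\rangle .\qedhere
\end{equation*}
\end{proof}

Now let $w=\sum w_ie_i\in\Omega$. In the matrix case put
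\begin{equation*}
L_i\xi=e_ie_i^*\xi,\qquad M_i(\zeta)\xi=e_ie_i^*\xi\zeta^*w .
\end{equation*}
In the Jordan case put
\begin{equation*}
L_i=\tfrac12D(e_i,e_i),\qquad M_i(\zeta)=L_iD(w,\zeta)-\tfrac12w_iD(e_i,\zeta),
\end{equation*}
so that $2w_iM_i(\zeta)=Q(w)Q(e_i,\zeta)$ by~\eqref{EQ.JORDAN}. For $\sigma\in\mathbf{R}^r$ define
\begin{equation}\label{EQ.YSIGMA}
\begin{split}
Y_\sigma(\zeta)&=Y(w;0,\zeta)-\sum_i(1-\sigma_i)\big(L_i-M_i(\zeta)\big),\\
N_\sigma(\zeta)&=\sum_i(1-\sigma_i)L_i\zeta .
\end{split}
\end{equation}
If $x=\sum x_ie_i$ with real $x_i$, and $\sigma_i=1-w_ix_i$, then these are just $Y(w;x,\zeta)$ and $N(w;x,\zeta)$.

The operator $Y_\sigma(w)$ is self-adjoint. In the Jordan case it acts on $V_{ij}$ as $\frac12(\sigma_iy_j+\sigma_jy_i)$, where $\sigma_0=1$. In the matrix case $B(w,w)^{-1}Y_\sigma(w)=\sum\sigma_iy_i^{-1}L_i$. In both cases
\begin{equation}\label{EQ.TRACE}
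\tr\big(B(w,w)^{-1}Y_\sigma(w)\big)=\gamma\sum_{i=1}^r\frac{\sigma_i}{y_i}+r(\nu_0-\gamma).
\end{equation}

\begin{lemma}\label{LE.POINTWISE}
Write $\sigma^2=(\sigma_1^2,\dots,\sigma_r^2)$. For all $\zeta\in\Omega$ and $\sigma\in\mathbf{R}^r$,
\begin{equation*}
Y_\sigma(\zeta)Y_\sigma(\zeta)^*\le Y_{\sigma^2}(\zeta)+Y_{\sigma^2}(\zeta)^*-Y_{\sigma^2}(w).
\end{equation*}
\end{lemma}

\begin{proof}
The two triples with $\gamma\ne\nu_0$ are subtriples of tube type triples of rank $r+1$, namely the skew-symmetric matrices of order $2r+2$ and the exceptional triple of dimension $27$. Minimal tripotents stay minimal. Taking $w_{r+1}=0$ and $\sigma_{r+1}=1$ in the larger triple and restricting to $V$, we see that it is enough to treat the matrix case and the tube type Jordan case. In these cases
\begin{equation*}
\sum_iL_i=I,\qquad Y_\sigma(\zeta)=\sum_i\sigma_i\big(L_i-M_i(\zeta)\big).
\end{equation*}
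By continuity we may assume that all $w_i>0$.

We claim that
\begin{equation}\label{INEQ.CLAIM}
|\langle M_i(\zeta)\xi,\eta\rangle|^2\le\langle L_i\xi,\xi\rangle\,\langle M_i(w)\eta,\eta\rangle .
\end{equation}
Granting this, $M_i(\zeta)=C_iL_i^{1/2}$ for an operator $C_i$ with $C_iC_i^*\le M_i(w)$. The map $\xi\mapsto(L_i^{1/2}\xi)_i$ is an isometry, and so
\begin{equation*}
\begin{split}
Y_\sigma(\zeta)Y_\sigma(\zeta)^*&\le\sum_i\sigma_i^2(L_i^{1/2}-C_i)(L_i^{1/2}-C_i)^*\\
&\le\sum_i\sigma_i^2\big(L_i-M_i(\zeta)-M_i(\zeta)^*+M_i(w)\big).
\end{split}
\end{equation*}
This is the assertion of the lemma.

In the matrix case $\langle M_i(\zeta)\xi,\eta\rangle$ is the Hilbert--Schmidt product of $e_ie_i^*\xi\zeta^*$ and $e_ie_i^*\eta w^*$, so~\eqref{INEQ.CLAIM} is clear.

In the Jordan case write $c=e_i$. By the first identity in~\eqref{EQ.JORDAN}, an element $x=Q(\xi)c$ satisfies $Q(x)V\subset\mathbf{C}x$. Hence it is a multiple of a minimal tripotent, and $|\langle Q(\xi)c,\zeta\rangle|\le|Q(\xi)c|$.

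Let $\lambda c$ and $\xi'$ be the components of $\xi$ in the eigenspaces of $L_i$ with eigenvalues $1$ and $\frac12$. Then $Q(\xi)c=\lambda^2c+\lambda\xi'+Q(\xi')c$ is an orthogonal sum. If $Q(\xi')c\ne0$, it equals $tc'$ with $t>0$ and $c'$ a minimal tripotent orthogonal to $c$. Since $Q(c)\xi'=Q(c')\xi'=0$ and $Q(c+c')$ is a contraction,
\begin{equation*}
t=\tfrac12\langle\xi',Q(c,c')\xi'\rangle=\tfrac12\langle\xi',Q(c+c')\xi'\rangle\le\tfrac12|\xi'|^2 .
\end{equation*}
Therefore $|Q(\xi)c|\le|\lambda|^2+\frac12|\xi'|^2=\langle L_i\xi,\xi\rangle$.

Polarizing the symmetric bilinear form $\langle\{\xi,c,\eta\},\zeta\rangle=\langle\eta,Q(c,\zeta)\xi\rangle$, we obtain
\begin{equation*}
|\langle Q(c,\zeta)\xi,\eta\rangle|\le2\,|L_i^{1/2}\xi|\,|L_i^{1/2}\eta| .
\end{equation*}
Replace $\eta$ by $Q(w)\eta/(2w_i)$. This gives~\eqref{INEQ.CLAIM}, because $w_i^{-2}Q(w)L_iQ(w)=M_i(w)$. Indeed, both operators equal $w_i^2$ on $V_{ii}$, equal $\frac12w_j^2$ on $V_{ij}$ for $j\ne i$, and vanish on the other Peirce spaces.
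\end{proof}

\subsection{A theorem on the Fisher information}
For $0\le\rho\in L^1(m)$ and $\alpha\ge0$ let
\begin{equation*}
I_\alpha(\rho)=\int_\Omega\big|2\partial\sqrt\rho+\alpha\sqrt\rho\,\partial\Phi\big|^2dm
=\int_\Omega\rho\,\big|\partial\log(\rho/h^\alpha)\big|^2dm
\end{equation*}
if $\sqrt\rho$ lies in the Sobolev space $W^{1,2}$ of the invariant metric, and let $I_\alpha(\rho)=\infty$ otherwise. This functional is lower semicontinuous on $L^1(m)$. In this subsection we prove the following.

\begin{theorem}\label{TH.FISHER}
There is a constant $\theta<\nu/\kappa$ such that $I_\nu(T\rho)\le\theta I_\kappa(\rho)$ for all $0\le\rho\in L^1(m)$.
\end{theorem}

The main step is a formula for the gradient of $T\rho$. From now on, $Y_\sigma$ and $N_\sigma$ are formed with the random variables~\eqref{EQ.RANDOM}.

\begin{lemma}\label{LE.GRADIENT}
Let $\rho\in C_c^\infty(\Omega)$, $u=T\rho$, $\zeta\in\Omega$ and $\xi\in V$. Then
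\begin{equation*}
\big(\partial u-\nu u\,\partial\log h_\zeta\big)_0(\xi)
=\frac\nu{\kappa-\gamma}\,\tE\Big[\big(\partial\rho-\kappa\rho\,\partial\log h_\zeta\big)_w\big(Y_\sigma(\zeta)\xi\big)\Big],
\end{equation*}
where the subscripts indicate the points at which the forms are taken.
\end{lemma}

\begin{proof}
The derivative $\partial_\xi$ of $z\mapsto f(\psi_z(w))$ at $z=0$ is $Z_\xi f(w)$, where
\begin{equation*}
Z_\xi f(w)=\partial_\xi f(w)-\bar\partial_{Q(w)\xi}f(w).
\end{equation*}
The vector field $Z_\xi$ is a complex combination of Killing fields, so it is skew with respect to $m$. Put
\begin{equation*}
X_\xi U=h^{-\kappa}Z_\xi(h^\kappa U)=Z_\xi U-\kappa\langle\xi,\cdot\rangle U .
\end{equation*}
If $U\in C^1(\overline\Omega)$ and $u=T(\omega_\kappa U)$, then
\begin{equation}\label{EQ.U.ZERO}
u(0)=c_\nu\E\,U(w),\qquad\partial_\xi u(0)=c_\nu\E\,X_\xi U(w).
\end{equation}
By~\eqref{EQ.LOGH} and Lemma~\ref{LE.Y},
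\begin{equation*}
\partial\log(h_\zeta/h)_w\big(Y_\sigma(\zeta)\xi\big)=\langle\xi,\zeta-N_\sigma(\zeta)\rangle .
\end{equation*}
This holds for every $\sigma$, since both sides are affine in $\sigma$ and continuous in the $w_i$. The lemma is therefore a consequence of the identity
\begin{equation}\label{EQ.STEIN}
\frac{\kappa-\gamma}\nu\,\E\,X_\xi U(w)
=\E\Big[\partial_{Y_\sigma(\zeta)\xi}U(w)-\big\langle\xi,\gamma\zeta-\kappa N_\sigma(\zeta)\big\rangle U(w)\Big].
\end{equation}
The coefficients in~\eqref{EQ.STEIN} are bounded, so it suffices to prove it for $U=f\bar f_1$ with analytic polynomials $f,f_1$. In the first three steps we assume that $\kappa>g+\nu+1$.

\smallskip
\emph{Step 1: the density of $w$.} Put $y=e-\tau$. The pair $(\tau,\beta)$ has density proportional to
\begin{equation*}
\det(\tau)^b\det(\beta-\tau)^{\kappa-g}\det(\beta)^{-\nu}\det(e-\beta)^{\nu-n_0}.
\end{equation*}
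After the substitution $e-\beta=P(y^{1/2})x$, the law of $(\tau,x)$ is proportional to
\begin{equation*}
\det(\tau)^b\det(y)^{\kappa+\nu-g}\Lambda\,d\tau\,d\mathrm B_{\nu,\kappa-\nu_0}(x),
\qquad\Lambda=\det(y)^{-\nu}\det(y^{-1}-x)^{-\nu}.
\end{equation*}
Hence under $\tE$ the density of $w$ with respect to $m$ is proportional to $h^\nu F$, where $F=\int\Lambda\,d\mathrm B_{\nu,\kappa-\nu_0}$ is a symmetric function of $y_1,\dots,y_r$. Since $\Lambda=\det(e-P(x^{1/2})y)^{-\nu}\le\det(e-x)^{-\nu}$ and $\kappa-g>\nu+1$, the function $F$ is $C^1$ on $[0,1]^r$.

Integration by parts now gives
\begin{equation}\label{EQ.SCORE}
\E\,X_\xi U(w)=\nu\,\E\big[\langle\xi,\hat w\rangle U(w)\big],
\end{equation}
where $\hat w$ is defined by $\nu\langle\xi,\hat w\rangle=-Z_\xi\log(h^\nu F)$. Explicitly,
\begin{equation*}
\hat w=\sum_i\hat w_ie_i,\qquad \hat w_i=w_i\Big(1+\frac{y_i}\nu\frac{\partial\log F}{\partial y_i}\Big).
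\end{equation*}

\smallskip
\emph{Step 2: we show that}
\begin{equation}\label{EQ.CONTIGUOUS}
1-w_i\hat w_i=\E[\sigma_i\mid\tau].
\end{equation}
Consider the vector field $v(x)=\frac12\{x,c_i,e-x\}$ on $\{0<x<e\}$, and write $x_i=\langle x,c_i\rangle$. The divergence of $v$ is $n_0(1-2x_i)$. Also $v\log\det x=1-x_i$ and $v\log\det(e-x)=-x_i$. So $v$ is tangent to the boundary, and its divergence with respect to $\mathrm B_{\nu,\kappa-\nu_0}$ is $\nu(1-x_i)-(\kappa-\nu_0)x_i$.

Put $R=(y^{-1}-x)^{-1}$. From $x=y^{-1}-R^{-1}$ we get
\begin{equation*}
\tfrac12\{x,R,e-x\}=\tfrac12\{y^{-1},R,e-y^{-1}\}+y^{-1}-e+x .
\end{equation*}
Therefore
\begin{equation*}
\begin{split}
v\log\Lambda=\nu\langle R,v\rangle
&=\nu x_i+\nu(1-y_i)\Big(\frac1{y_i}-\frac{\langle R,c_i\rangle}{y_i^2}\Big)\\
&=\nu x_i-(1-y_i)\frac{\partial\log\Lambda}{\partial y_i}.
\end{split}
\end{equation*}
The divergence theorem applied to $\Lambda v$ gives
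\begin{equation*}
\nu F-(1-y_i)\frac{\partial F}{\partial y_i}=(\kappa-\nu_0)\int x_i\Lambda\,d\mathrm B_{\nu,\kappa-\nu_0}.
\end{equation*}
Multiply by $y_i/(\nu F)$ and use $y_ix_i=\langle e-\beta,c_i\rangle$. This proves~\eqref{EQ.CONTIGUOUS}.

\smallskip
\emph{Step 3: proof of~\eqref{EQ.STEIN} for large $\kappa$.} Let $\Pi$ be the orthogonal projection of $L^2(\mu_\kappa)$ onto $A^2_\kappa$. For $\eta\in\Omega$ let $k_\eta=h(\cdot,\eta)^{-\kappa}$. By Lemma~\ref{LE.T} and invariance, $T(c_\kappa h_\eta^\kappa)=c_\nu h_\eta^\nu$. Differentiating at $0$ with the help of~\eqref{EQ.U.ZERO}, we find
\begin{equation*}
\E\,X_\xi|k_\eta|^2(w)=\nu\langle\xi,\eta\rangle\,\E|k_\eta(w)|^2 .
\end{equation*}
On the other hand, $\Pi(\langle\xi,\cdot\rangle k_\eta)=\langle\xi,\eta\rangle k_\eta$. Compare Taylor coefficients in $\eta,\bar\eta$ and use~\eqref{EQ.SCORE}. For all analytic polynomials $f,f_1$ this gives
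\begin{equation*}
\E\big[\langle\xi,\hat w\rangle f(w)\overline{f_1(w)}\big]=\E\big[\Pi(\langle\xi,\cdot\rangle f)(w)\,\overline{f_1(w)}\big].
\end{equation*}
Consequently, let $H(z,x)$ be an analytic polynomial in $z$ which is affine in $\bar x$, and suppose that $\Pi$ annihilates $H(z,z)$. Then
\begin{equation}\label{EQ.H}
\E\big[H(w,\hat w)\overline{f_1(w)}\big]=0 .
\end{equation}

We apply this to
\begin{equation*}
H(z,x)=\partial_{Y(z;x,\zeta)\xi}f(z)-\big\langle\xi,(\kappa-\gamma)x+\gamma\zeta-\kappa N(z;x,\zeta)\big\rangle f(z).
\end{equation*}
With $\dv=\sum\partial/\partial z_j$, formula~\eqref{EQ.LOGH} and Lemma~\ref{LE.Y} give
\begin{equation*}
h^{\kappa-g}H(z,z)=\dv\big(h^{\kappa-g}f\,Y(z;z,\zeta)\xi\big).
\end{equation*}
So $H(z,z)$ is orthogonal to $A^2_\kappa$, and~\eqref{EQ.H} holds. Since~\eqref{EQ.YSIGMA} is affine in $\sigma$, \eqref{EQ.CONTIGUOUS} shows that $Y(w;\hat w,\zeta)$ and $N(w;\hat w,\zeta)$ are the conditional expectations of $Y_\sigma(\zeta)$ and $N_\sigma(\zeta)$ given $\tau$ and $k$. Now~\eqref{EQ.H} and~\eqref{EQ.SCORE} yield~\eqref{EQ.STEIN}.

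\smallskip
\emph{Step 4: general $\kappa$.} Fix $\nu,\xi,\zeta$ and the polynomial $U$, and average the integrand on the right of~\eqref{EQ.STEIN} over $k$. Since $K$ is transitive on frames, the result has the form $A_0+\sum\sigma_iA_i$, where the $A_i$ are polynomials in $w_1,\dots,w_r$ and $\kappa$.

The integrand does not change if a pair $(w_j,e_j)$ is replaced by $(-w_j,-e_j)$, or if the indices are permuted. So $A_0$ is a symmetric polynomial in the $w_j^2$. For $i\ge1$ we have $A_i=\sum_lS_l\,w_i^{2l}$, with symmetric polynomials $S_l$ in the $w_j^2$ which do not depend on $i$. Since $\sum_i\langle e-\beta,c_i\rangle w_i^{2l}=\langle e-\beta,\tau^l\rangle$, the average is a polynomial in $\beta$, $\tau$ and $\kappa$. The same is true on the left of~\eqref{EQ.STEIN}.

By~\eqref{EQ.COND} and~\eqref{EQ.BETA}, each side of~\eqref{EQ.STEIN} is thus given, for all $\kappa\in\nu+W$, by a single rational function of $\kappa$ with no poles in $\kappa>\nu$. The two functions agree for large $\kappa$, and hence everywhere.
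\end{proof}

\begin{proof}[Proof of Theorem~\ref{TH.FISHER}]
By density and lower semicontinuity we may assume that $\rho=f^2$ with real $f\in C_c^\infty(\Omega)$. Put $u=T\rho$ and $\alpha=2\partial f+\kappa f\,\partial\Phi$. For $\psi\in G$ define $\eta(\psi,z)\in V$ by $(\psi^*\alpha)_z(\xi)=\langle\xi,\eta(\psi,z)\rangle$. Then $I_\kappa(\rho)=\int_G|\eta(\psi,0)|^2d\psi$.

Apply Lemma~\ref{LE.GRADIENT} to $\rho\circ\psi$ with $\zeta=\psi^{-1}(0)$, so that $h_\zeta=h\circ\psi$. The Cauchy--Schwarz inequality gives
\begin{equation*}
|\partial u+\nu u\,\partial\Phi|^2(\psi(0))\le\frac{\nu^2}{(\kappa-\gamma)^2}\,u(\psi(0))\;\tE\big|Y_\sigma(\psi^{-1}(0))^*\eta(\psi,w)\big|^2 .
\end{equation*}
Divide by $u$ and integrate over $G$. For fixed values of the random variables, substitute $\psi\psi_w^{-1}$ for $\psi$. With $B=B(w,w)$ we obtain
\begin{equation*}
I_\nu(u)\le\frac{\nu^2}{(\kappa-\gamma)^2}\,\tE\int_G\big|Y_\sigma\big(\psi_w(\psi^{-1}(0))\big)^*B^{-1/2}\eta(\psi,0)\big|^2d\psi .
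\end{equation*}

Estimate the integrand by Lemma~\ref{LE.POINTWISE}. Then replace $\psi$ by $\psi\circ e^{it}$ and average over $t$. The vector $\eta(\psi,0)$ changes only by a unimodular factor. The majorant in Lemma~\ref{LE.POINTWISE} is real affine in $\zeta$, and the mean of $\psi_w(e^{-it}\psi^{-1}(0))$ is $\psi_w(0)=w$. So the inner integral is at most
\begin{equation*}
\int_G\big\langle B^{-1/2}Y_{\sigma^2}(w)B^{-1/2}\eta(\psi,0),\eta(\psi,0)\big\rangle d\psi
=\frac{\tr(B^{-1}Y_{\sigma^2}(w))}d\,I_\kappa(\rho).
\end{equation*}
The equality follows by averaging over $K$ and using Schur's lemma. By~\eqref{EQ.TRACE} and~\eqref{INEQ.SIGMA}, $I_\nu(u)\le\theta I_\kappa(\rho)$ with
\begin{equation*}
\theta=\frac{\gamma(\kappa-\nu_0)(\nu-\nu_0)+(\nu_0-\gamma)\nu^2}{\nu_0(\kappa-\gamma)^2}.
\end{equation*}

If $\gamma=\nu_0$, then $\theta=(\nu-\nu_0)/(\kappa-\nu_0)<\nu/\kappa$. Otherwise $\nu_0-\gamma=b/2$, and
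\begin{equation*}
\nu_0(\kappa-\gamma)^2\Big(1-\frac\kappa\nu\theta\Big)=\frac b2(\kappa\eps-\gamma\nu_0)+\gamma\nu_0\,\eps\,\frac{\kappa-\nu_0}\nu .
\end{equation*}
For skew-symmetric matrices of order $2r+1$ we have $b=2$, $\nu_0=2r+1$, $\eps\ge2$ and $\nu>4r-1$. Hence $\kappa-\nu_0\ge\nu/2$, and the right side is at least $\kappa\eps$. In dimension $16$ we have $b=4$, $\gamma=6$, $\nu_0=8$, $\eps\ge3$ and $\nu>11$. Again $\kappa-\nu_0\ge\nu/2$, and the right side is at least $2(42-48)+72>0$.
\end{proof}

\section{The proof of the main theorem}

Let $\mathcal R$ be the set of bounded probability densities $\rho$ (with respect to $m$) for which $\int\Phi\rho\,dm<\infty$. It is preserved by $G$, by $T$, and by the heat semigroup $H_t=e^{t\Delta}$. The operators $T$ and $H_t$ commute, since both are convolutions with $K$-bi-invariant measures.

For $\rho\in\mathcal R$ the quantities
\begin{equation*}
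S(\rho)=-\int\rho\log\rho\,dm,\qquad\Ent_\kappa(\rho)=\int\rho\log\frac\rho{\omega_\kappa}\,dm
\end{equation*}
are finite. Because $T\Phi-\Phi$ is constant, there is a constant $C_0$ such that
\begin{equation}\label{EQ.J}
\mathcal J(\rho):=\frac1\kappa\Ent_\kappa(\rho)-\frac1\nu\Ent_\nu(T\rho)=\frac1\nu S(T\rho)-\frac1\kappa S(\rho)+C_0 .
\end{equation}
Thus $\mathcal J$ is $G$-invariant, and $\mathcal J(\omega_\kappa)=0$.

\begin{theorem}\label{TH.ENTROPY}
For every $\rho\in\mathcal R$,
\begin{equation*}
\Ent_\nu(T\rho)\le\frac\nu\kappa\,\Ent_\kappa(\rho).
\end{equation*}
If $\rho_j\in\mathcal R$, $\mathcal J(\rho_j)\to0$ and $\rho_j\to\rho$ in $L^1(m)$, then $\rho=c_\kappa h_\zeta^\kappa$ for some $\zeta\in\Omega$.
\end{theorem}

We begin with a compactness statement.

\begin{lemma}\label{LE.COMPACT}
If $\rho_j\in\mathcal R$ and $I_\kappa(\rho_j)\to0$, then $\rho_j\to\omega_\kappa$ in $L^1(m)$ and $\liminf\mathcal J(\rho_j)\ge0$.
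\end{lemma}

\begin{proof}
We may pass to subsequences freely. The functions $f_j=\sqrt{\rho_j/\omega_\kappa}$ are unit vectors in $L^2(\mu_\kappa)$, and $\int|\partial f_j|^2d\mu_\kappa\to0$. So they converge locally in $L^2$ to a constant $\lambda\ge0$.

To see that no mass escapes we use a Lyapunov function, as in~\cite{BBCG}. Let $\mathcal L$ be the generator of the form $\int|\partial f|^2d\mu_\kappa$. On $K$-invariant functions, in the variables $\tau_i=1-y_i$,
\begin{equation*}
\mathcal Lf=\frac1\varpi\sum_i\frac\partial{\partial\tau_i}\Big(\varpi\,\tau_iy_i^2\frac{\partial f}{\partial\tau_i}\Big),\qquad
\varpi=\prod_i\tau_i^by_i^{\kappa-g}\prod_{i<j}|\tau_i-\tau_j|^a .
\end{equation*}
Take $0<\alpha<\min(1,\kappa-g+1)$ and $\Xi=\sum y_i^{-\alpha}$, a smooth function on $\Omega$. The derivative of $t(1-t)^{1-\alpha}$ on $(0,1)$ is at most one, and so
\begin{equation*}
\mathcal L\Xi\le\alpha d-\alpha(\kappa-g+1-\alpha)\sum_i\tau_iy_i^{-\alpha}.
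\end{equation*}
Hence $-\mathcal L\Xi/\Xi\ge\delta>0$ outside a compact set $\Omega'$. Integration by parts gives $\int(-\mathcal L\Xi/\Xi)f^2d\mu_\kappa\le\int|\partial f|^2d\mu_\kappa$ for compactly supported $f$. Using cut-offs, we obtain for all real $f\in L^2(\mu_\kappa)$ of finite energy
\begin{equation*}
\delta\int_\Omega f^2d\mu_\kappa\le\int_\Omega|\partial f|^2d\mu_\kappa+C\int_{\Omega'}f^2d\mu_\kappa .
\end{equation*}
With $f=f_j-\lambda$ this shows that $f_j\to\lambda$ in $L^2(\mu_\kappa)$. So $\lambda=1$. We may now assume that $\rho_j\to\omega_\kappa$ and $u_j:=T\rho_j\to\omega_\nu$, in $L^1(m)$ and almost everywhere.

Write
\begin{equation}\label{EQ.J.SPLIT}
\mathcal J(\rho)=\Big(\frac1\nu-\frac1\kappa\Big)S(\rho)+\frac1\nu\big(S(T\rho)-S(\rho)\big)+C_0 .
\end{equation}
The functions $\sqrt{\rho_j}$ are bounded in $W^{1,2}$. By the Sobolev inequality, $\rho_j$ is bounded in some $L^t(m)$ with $t>1$. So $\int\rho_j\log^+\rho_j\,dm\to\int\omega_\kappa\log^+\omega_\kappa\,dm$, and Fatou's lemma gives $\liminf S(\rho_j)\ge S(\omega_\kappa)$. Finally,
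\begin{equation*}
S(u_j)-S(\rho_j)=\int_G\tE\,\Gamma\big(\rho_j(\psi(w)),u_j(\psi(0))\big)\,d\psi,
\end{equation*}
where $\Gamma(x,x')=x\log(x/x')-x+x'\ge0$. Fatou's lemma applies to this term as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TH.ENTROPY}]
Below, $c$ and $C$ denote positive constants which depend only on $\Omega$, $\nu$ and $\kappa$. Put
\begin{equation*}
\Theta(\rho)=\kappa\int|z|^2\rho\,dm-\nu\int|z|^2\,T\rho\,dm .
\end{equation*}

\emph{The heat flow.} For $\rho\in\mathcal R$ we have de Bruijn's identity
\begin{equation*}
S(H_t\rho)-S(\rho)=\int_0^tI_0(H_{t'}\rho)\,dt' .
\end{equation*}
To justify it, apply the $L^2$ theory of the heat equation to $(x+\delta)\log(x+\delta)-\delta\log\delta$ in place of $x\log x$. Then let $\delta\to0$, using monotone convergence on both sides.

By~\eqref{EQ.PHI}, for a probability density $\rho$,
\begin{equation*}
I_\alpha(\rho)=I_0(\rho)-2\alpha d+\alpha^2\int|z|^2\rho\,dm .
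\end{equation*}
So, whenever $I_0(\rho)<\infty$, Theorem~\ref{TH.FISHER} gives
\begin{equation*}
\frac{I_0(T\rho)}\nu-\frac{I_0(\rho)}\kappa=\Theta(\rho)+\frac{I_\nu(T\rho)}\nu-\frac{I_\kappa(\rho)}\kappa\le\Theta(\rho)-cI_\kappa(\rho).
\end{equation*}
Also $\Theta(H_t\rho)\le\Theta(\rho)+Ct$, by~\eqref{EQ.PHI}. Therefore
\begin{equation}\label{INEQ.HEAT}
\mathcal J(H_t\rho)+c\int_0^tI_\kappa(H_{t'}\rho)\,dt'\le\mathcal J(\rho)+t\,\Theta(\rho)+Ct^2 .
\end{equation}

The heat kernel at time one is bounded, so $S(H_1\rho)\ge-C$. Since $T$ does not decrease $S$, \eqref{EQ.J.SPLIT} gives $\mathcal J(H_1\rho)\ge-C$. As $\Theta\le\kappa r$, it follows from~\eqref{INEQ.HEAT} that $\mathcal J_*=\inf_{\mathcal R}\mathcal J$ is finite.

\smallskip
\emph{Centering.} Call $\rho$ centered if $\int z\rho\,dm=0$. For $\rho\in\mathcal R$, the function $\zeta\mapsto-\int\rho\log h_\zeta\,dm$ is continuous and tends to $\infty$ at $\partial\Omega$. Let $\zeta_0$ be a point at which it is least. For $\rho\circ\psi_{\zeta_0}$ the corresponding minimum is at $0$. Differentiating~\eqref{EQ.MOBIUS} there, we see that $\rho\circ\psi_{\zeta_0}$ is centered.

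\smallskip
\emph{Affine perturbations.} Let $\rho\in\mathcal R$ be centered, with $\mathcal J(\rho)\le\mathcal J_*+\delta^4$ and $0<\delta\le1/(2\sqrt r)$. Let $\ell$ be one of the $2d$ real coordinates of $z$, and put $u=T\rho$. Then $\rho^\pm=(1\pm\delta\ell)\rho$ belong to $\mathcal R$, and $T\rho^\pm=(1\pm\delta\ell')u$, where $\ell'=T(\ell\rho)/u$. Since $|\ell|,|\ell'|\le\sqrt r$, Taylor's formula in~\eqref{EQ.J} gives
\begin{equation*}
\frac{\mathcal J(\rho^+)+\mathcal J(\rho^-)}2\le\mathcal J(\rho)+\frac{\delta^2}2\Big(\frac1\kappa\int\ell^2\rho\,dm-\frac1\nu\int\ell'^2u\,dm\Big)+C\delta^4 .
\end{equation*}
By Lemma~\ref{LE.T}, $T\ell=\ell$, so $\int\ell\ell'u\,dm=\int\ell^2\rho\,dm$. Expanding $(\ell'-\frac\nu\kappa\ell)^2\ge0$, we get
\begin{equation*}
\int\ell'^2u\,dm\ge\frac{2\nu}\kappa\int\ell^2\rho\,dm-\frac{\nu^2}{\kappa^2}\int\ell^2u\,dm .
\end{equation*}
Insert this, use $\mathcal J(\rho^\pm)\ge\mathcal J_*$, and sum over $\ell$. The result is $\delta^2\Theta(\rho)/(2\kappa^2)\le C\delta^4$, that is,
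\begin{equation}\label{INEQ.THETA}
\Theta(\rho)\le C\delta^2 .
\end{equation}

\smallskip
\emph{Conclusion.} For $\rho$ as in the last step and $t\le\delta^2$, the right side of~\eqref{INEQ.HEAT} is at most $\mathcal J_*+C\delta^4$, by~\eqref{INEQ.THETA}. Taking $t=\delta^2$ we get $\int_0^{\delta^2}I_\kappa(H_t\rho)\,dt\le C\delta^4$. Hence there is $t\le\delta^2$ with
\begin{equation*}
I_\kappa(H_t\rho)\le C\delta^2,\qquad\mathcal J(H_t\rho)\le\mathcal J_*+C\delta^4 .
\end{equation*}

Thus, for any minimizing sequence $\rho_j$, there are $\psi_j\in G$ and $t_j\to0$ such that $\tilde\rho_j=(H_{t_j}\rho_j)\circ\psi_j$ is minimizing and $I_\kappa(\tilde\rho_j)\to0$. By Lemma~\ref{LE.COMPACT}, $\mathcal J_*=0$ and $\tilde\rho_j\to\omega_\kappa$ in $L^1(m)$. This proves the inequality.

If in addition $\rho_j\to\rho$ in $L^1(m)$, then $H_{t_j}\rho_j\to\rho$, and so $\rho\circ\psi_j\to\omega_\kappa$ in $L^1(m)$. This forces the $\psi_j$ to stay in a compact subset of $G$. Hence $\rho$ is a translate of $\omega_\kappa$.
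\end{proof}

\begin{proof}[Proof of Theorem~\ref{TH.MAIN}]
Let $s=\kappa/\nu$ and $U\not\equiv0$. Suppose first that $U$ is bounded. Put
\begin{equation*}
A=\int U\,d\mu_\nu,\qquad A'=\int U^sd\mu_\kappa,\qquad\rho=U^s\omega_\kappa/A'\in\mathcal R .
\end{equation*}
We use Lemma~\ref{LE.T}, the symmetry of $T$, and Jensen's inequality, in this order:
\begin{equation*}
\int\rho\log U\,dm\le\int\rho\,T(\log U)\,dm=\int T\rho\,\log U\,dm\le\Ent_\nu(T\rho)+\log A .
\end{equation*}
Since $\Ent_\kappa(\rho)=s\int\rho\log U\,dm-\log A'$, this means that
\begin{equation}\label{INEQ.DEFICIT}
\kappa\,\mathcal J(\rho)\le\log(A^s/A').
\end{equation}
By Theorem~\ref{TH.ENTROPY}, $A'\le A^s$.

For general $U$, apply this to the bounded functions $U_j(z)=U(t_jz)$, where $t_j\uparrow1$. Circular means of subharmonic functions are continuous and increasing in the radius. So both integrals for $U_j$ increase to those for $U$, and~\eqref{INEQ.MAIN} follows.

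Suppose that equality holds. We have $U_j^s\to U^s$ locally in $L^1$ and the integrals converge, so $U_j^s\to U^s$ in $L^1(\mu_\kappa)$. Thus the densities $\rho_j$ formed from $U_j$ converge in $L^1(m)$ to a multiple of $U^sh^\kappa$. By~\eqref{INEQ.DEFICIT}, $\mathcal J(\rho_j)\to0$. Theorem~\ref{TH.ENTROPY} now gives $U=C|h(\cdot,\zeta)|^{-2\nu}$ almost everywhere. Both sides are plurisubharmonic, so this holds everywhere. Conversely, for such $U$ both sides of~\eqref{INEQ.MAIN} equal $C^sh(\zeta)^{-\kappa}$.

The last assertion of the theorem is the case $U=|f|^p$.
\end{proof}

\section{On the Burbea inequality}

\subsection{The Burbea inequality for all exponents}
We can now free Theorem~\ref{TH.HILBERT} from the Hilbert space structure. The next result is the counterpart, for Bergman spaces on $\Omega$, of Markovi\'c's theorem on Hardy spaces in the polydisc~\cite{MARKOVIC}. It needs no condition on the weights beyond $\nu_j>g-1$.

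\begin{theorem}\label{TH.BURBEA}
Let $l\ge2$. For $j=1,\dots,l$ let $0<p_j<\infty$, $\nu_j>g-1$ and $f_j\in A^{p_j}_{\nu_j}$, and put $\kappa=\sum_j\nu_j$. Then
\begin{equation*}
\int_\Omega\prod_{j=1}^l|f_j|^{p_j}d\mu_\kappa\le\prod_{j=1}^l\|f_j\|_{p_j,\nu_j}^{p_j}.
\end{equation*}
Equality holds if and only if some $f_j$ vanishes identically, or there are constants $C_j$ and a single point $\zeta\in\Omega$ such that $f_j(z)=C_j\,h(z,\zeta)^{-2\nu_j/p_j}$ for all $j$.
\end{theorem}

\begin{proof}
We have $\kappa-\nu_j>g-1$, so $\kappa-\nu_j\in W$. Apply H\"older's inequality with the exponents $\kappa/\nu_j$, and then Theorem~\ref{TH.MAIN} to each factor.

Suppose that equality holds and no $f_j$ vanishes identically. Then each $f_j$ has the stated form with some point $\zeta_j$. Equality in H\"older's inequality makes the functions $|h(\cdot,\zeta_j)|^{-2\kappa}$ proportional, so the points coincide. The converse is immediate.
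\end{proof}

The inductive argument of~\cite{MARKOVIC} carries Theorem~\ref{TH.MAIN} over to reducible domains.

\begin{proposition}\label{PR.PRODUCT}
Let $\Omega_1,\dots,\Omega_l$ be irreducible, with genera $g_i$, generic norms $h_i$ and Wallach sets $W_i$. Let $\nu_i>g_i-1$ and $(s-1)\nu_i\in W_i$ for all $i$, and write $\mu_\nu=\mu_{\nu_1}\times\dots\times\mu_{\nu_l}$. If $U\in L^1(\mu_\nu)$ is logarithmically plurisubharmonic in $\Omega_1\times\dots\times\Omega_l$, then
\begin{equation*}
\int U^sd\mu_{s\nu}\le\Big(\int U\,d\mu_\nu\Big)^s .
\end{equation*}
Equality holds exactly for $U=C\prod_i|h_i(z_i,\zeta_i)|^{-2\nu_i}$.
\end{proposition}

\begin{proof}
Write $z=(z_1,z')$ and $\nu=(\nu_1,\nu')$, and put $U'(z')=\int U(z_1,z')\,d\mu_{\nu_1}(z_1)$. For $z'$ in a compact set, the submean property bounds $U(z_1,z')$ by a fixed multiple of $\int U(z_1,\cdot)\,d\mu_{\nu'}$. So $U'$ is finite and upper semicontinuous, and hence logarithmically plurisubharmonic. Theorem~\ref{TH.MAIN} in $z_1$, followed by the induction hypothesis for $U'$, gives the inequality.

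If equality holds, then $U'$ is extremal. After an automorphism in $z'$ we may assume that $U'$ is constant. The two ends of
\begin{equation*}
U(z_1,0)\le\exp\int\log U(z_1,\cdot)\,d\mu_{\nu'}\le\int U(z_1,\cdot)\,d\mu_{\nu'}
\end{equation*}
then have the same integral with respect to $\mu_{\nu_1}$. By the equality case of Jensen's inequality, $U$ does not depend on $z'$, and Theorem~\ref{TH.MAIN} determines it. The converse is clear.
\end{proof}

\subsection{Remarks}
For the polydisc, Proposition~\ref{PR.PRODUCT} holds for all $s>1$. Letting $\nu_i\to1$ and using H\"older's inequality, one recovers the Hardy space inequality of~\cite{MARKOVIC}, and in one variable that of Carleman~\cite{CARLEMAN}.

The spaces $A^2_\nu$, $\nu>g-1$, carry the scalar holomorphic discrete series of the universal cover of $G$. The normalized reproducing kernels are the coherent states, and $|f|^2\omega_\nu$ is the Husimi density of a unit vector $f$. For $p=2$, Theorem~\ref{TH.MAIN} says that the coherent states are the only minimizers of the R\'enyi--Wehrl entropy
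\begin{equation*}
\frac1{1-s}\log\int_\Omega\big(|f|^2\omega_\nu\big)^sdm
\end{equation*}
whenever $(s-1)\nu\in W$. In particular this holds for all real $s\ge3/2$, in every such representation of every simple Hermitian group.

We have not proved~\eqref{INEQ.QUESTION} when $(s-1)\nu$ is smaller than $(r-1)a/2$ and is not a multiple of $a/2$. So for $r\ge2$ the limit $s\to1$, which is the Wehrl entropy itself, is not covered here. Our method cannot reach these values. Indeed, suppose that an invariant Markov operator carries $\omega_\kappa$ to $\omega_\nu$. Then $h(\zeta)^{\nu-\kappa}$ is a positive mixture of the functions $|h(w,\zeta)|^{-2\kappa}$. Hence $h(z,\zeta)^{\nu-\kappa}$ is positive definite, and $\kappa-\nu\in W$. Thus Theorem~\ref{TH.ENTROPY} covers exactly the pairs $\nu<\kappa$ for which such an operator exists.

\end{document}
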